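\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\CS}{{\rm CS}}
\newcommand{\Ob}{{\rm Ob}}
\newcommand{\Ind}{{\rm Ind}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\hol}{hol}
\newtheorem{theorem-intro}{Theorem}
\newtheorem{conjecture-intro}[theorem-intro]{Conjecture}
\newtheorem{prop-intro}[theorem-intro]{Proposition}
\newtheorem{cor-intro}[theorem-intro]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title{\large\bf Independence of Brieskorn spheres and character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Brieskorn spheres $\Sigma(a_1,a_2,a_3)$ with positive Fintushel--Stern invariant are linearly independent in the homology cobordism group. The argument turns a mod $2$ count of flat connections into a point of odd degree on a character variety.
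\end{abstract}

\section{Introduction}

The first subgroups of infinite rank in the homology cobordism group $\Theta^3_\Z$ were found among the Seifert fibered homology spheres \cite{Fur,FS90}. It is not known which linear relations hold among these manifolds. Some of them bound contractible four-manifolds \cite{CH}. In the other direction, Fintushel and Stern associated an odd integer $R(Y)$ to each $Y=\Sigma(a_1,\dots,a_n)$, and showed that $Y$ has infinite order if $R(Y)>0$ \cite{FS85}. Call $a=a_1\cdots a_n$ the \emph{product} of $Y$. Furuta's argument shows that a collection of Seifert spheres with $R>0$ is linearly independent, provided that their products are distinct \cite{Fur}; see also \cite[Corollary 2]{Dae}.

This proviso comes from the method. The sphere $Y$ is detected by a flat connection with Chern--Simons invariant $1/4a$, and the resulting numerical invariant $\Gamma_Y(1)=1/4a$ remembers only the product \cite[Theorem 6]{Dae}. Arbitrarily many spheres with $R>0$ can share a product. For example, $\Sigma(2,15,29)$, $\Sigma(3,10,29)$ and $\Sigma(5,6,29)$ do. Seiberg--Witten and Heegaard Floer theory give the independence of certain other families \cite{Sto,DHST}.

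In this paper we remove the proviso for \emph{Brieskorn spheres}, by which we mean the case $n=3$. All manifolds are smooth, the $a_i\geq 2$ are pairwise coprime, and $\Sigma(a_1,\dots,a_n)$ is oriented as the link of a singularity. If we write
\begin{equation}\label{eq:b}
-\frac1a=-b+\sum_i\frac{\omega_i}{a_i},\qquad 0<\omega_i<a_i,
\end{equation}
with $b$ and $\omega_i$ integers, then $R=2b-3$ \cite{NZ}. Thus a Brieskorn sphere has $R=\pm1$.

\begin{theorem-intro}\label{thm:main}
The Brieskorn spheres with $R>0$ are linearly independent in $\Theta^3_\Z$, and even in the $\Z/2$-homology cobordism group $\Theta^3_{\Z/2}$. More precisely, let $Y$ be such a sphere, with product $a$. Then no non-zero multiple of $Y$ lies in the subgroup of $\Theta^3_{\Z/2}$ generated by the other Brieskorn spheres with product $a$ and the Seifert spheres with product less than $a$.
\end{theorem-intro}

The second statement places no condition on the $R$-invariants of the other spheres. Our proof does not separate spheres with the same product and more than three singular fibers, since their flat connections need not be isolated. We leave this case open.

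\begin{conjecture-intro}
The Seifert fibered homology spheres with $R>0$ are linearly independent in $\Theta^3_\Z$.
\end{conjecture-intro}

The main step towards Theorem~\ref{thm:main} is an arithmetic statement about cobordisms. A \emph{character} will mean the character of a representation in $SL_2(\C)$. The characters of a Brieskorn sphere with product $a$ take values in the totally real field $K=\Q(\cos(\pi/a))$.

\begin{theorem-intro}\label{thm:odd}
Let $Y$ be a Brieskorn sphere with $R(Y)>0$ and product $a$. Let $W$ be a compact oriented four-manifold with the $\Z/2$-homology of a punctured $S^4$, and with
\[
\partial W=-Y\sqcup Y_1\sqcup\dots\sqcup Y_m .
\]
Suppose that each $Y_j$ is a Seifert sphere, with either orientation, whose product is at most $a$, and that $Y_j$ has three singular fibers if its product equals $a$. Then, after renumbering:
\begin{itemize}
\item[(i)] $Y_1$ is a Brieskorn sphere with product $a$ and the standard orientation;
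\item[(ii)] there are irreducible $SU(2)$ characters $\alpha$ of $Y$ and $\beta$ of $Y_1$ with $\CS(\alpha)=\CS(\beta)=1/4a$;
\item[(iii)] some character of $\pi_1(W)$, with values in an extension of $K$ of odd degree, restricts to $\alpha$ on $Y$, to $\beta$ on $Y_1$, and to the trivial character on $Y_2,\dots,Y_m$.
\end{itemize}
\end{theorem-intro}

It is well understood that instantons can force flat connections to extend over cobordisms \cite{Dae,NST}. Such extensions were recently used to show that graph homology spheres do not generate $\Theta^3_\Z$ \cite{MNT}. The new point in Theorem~\ref{thm:odd} is that the degree is odd. This produces representations in $SL_2(\R)$, which are much more restrictive.

\begin{prop-intro}\label{prop:real}
Let $W$ be as in Theorem~\ref{thm:odd}, and assume (i) and (ii). Suppose that for every embedding $\sigma\colon K\to\R$ there is a real-valued character of $\pi_1(W)$ which restricts to $\sig\alpha$ on $Y$, to $\sigma\beta$ on $Y_1$, and to the trivial character on the other boundary components. Then $Y$ and $Y_1$ have the same multiplicities.
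\end{prop-intro}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first statement follows from the second, applied to a sphere of largest product in a relation. Suppose that the second statement fails. Then a connected sum of copies of $-Y$ and of other spheres as in the statement bounds a $\Z/2$-homology ball. Attaching $3$-handles gives a manifold $W$ as in Theorem~\ref{thm:odd}, in which no $Y_j$ is $Y$ with its standard orientation. Every embedding of $K$ in $\R$ extends to any extension of $K$ of odd degree. Thus Theorem~\ref{thm:odd} supplies the hypotheses of Proposition~\ref{prop:real}. We conclude that $Y_1=Y$, a contradiction.
\end{proof}

Two consequences concern familiar families. The first was proved in \cite{Fur,FS90} for surgeries on one fixed torus knot.

\begin{cor-intro}
The manifolds $S^3_{1/n}(T_{p,q})$, for all $n\geq1$ and all coprime $1<p<q$, are linearly independent in $\Theta^3_\Z$.
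\end{cor-intro}

\begin{proof}
We have $S^3_{1/n}(T_{p,q})=-\Sigma(p,q,pqn-1)$, and $\Sigma(p,q,pqn-1)$ has $R=1$ \cite{FS85}. Since $p<q<pqn-1$, these Brieskorn spheres are distinct.
\end{proof}

The pretzel knots in the second have Alexander polynomial one. They have infinite order by \cite{FS85}, and Endo found an infinite independent set among them \cite{Endo}.

\begin{cor-intro}
The pretzel knots $P(-p,q,r)$, for all odd $1<p<q<r$ with $qr-pq-pr=-1$, are linearly independent in the smooth concordance group.
\end{cor-intro}

\begin{proof}
Taking branched double covers gives a homomorphism from the concordance group to $\Theta^3_{\Z/2}$. It sends $P(-p,q,r)$ to $\pm\Sigma(p,q,r)$. The hypothesis says that $-\frac1{pqr}=-2+\frac1p+\frac{q-1}q+\frac{r-1}r$, so $R=1$ by \eqref{eq:b}.
\end{proof}

Here is an outline of the proof of Theorem~\ref{thm:odd}. When products coincide, the moduli space used by Fintushel--Stern and Furuta need not be compact. Counting its ends shows that a certain perturbed count $N$ of flat connections on $W$ is odd. If these flat connections were non-degenerate, then $N$ would be the number of real points of a finite $K$-scheme, and we would be done. However, we have no control over $\pi_1(W)$, and the anti-self-duality equation is not algebraic over $K$. Two observations deal with this. First, in a finite-dimensional reduction, the equation has the same size as the relators of $\pi_1(W)$. Second, the obstruction bundle has trivial Stiefel--Whitney classes. Together they show that $N$ mod $2$ is the degree of a zero-cycle defined over $K$.

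\subsection*{Organization}
Section~\ref{sec:characters} describes the characters of Brieskorn spheres and proves Proposition~\ref{prop:real}. Section~\ref{sec:count} produces the odd count of flat connections. The Stiefel--Whitney classes are computed in Section~\ref{sec:index}, and the proof of Theorem~\ref{thm:odd} is completed in Section~\ref{sec:odd}.

\section{Characters of Brieskorn spheres}\label{sec:characters}

Let $Y=\Sigma(a_1,a_2,a_3)$ have product $a$. For suitable integers $b_i$,
\[
\pi_1(Y)=\langle x_1,x_2,x_3,h\mid h\text{ central},\ x_i^{a_i}=h^{-b_i},\ x_1x_2x_3=1\rangle .
\]
An irreducible representation in $SL_2(\C)$ sends $h$ to $\pm1$. It therefore sends $x_i$ to a matrix with eigenvalues $\exp(\pm2\pi\sqrt{-1}\,\theta_i)$, where $\theta_i\in\frac1{2a_i}\Z$. Every trace is an integer polynomial in the three numbers $2\cos(2\pi\theta_i)$, so it is an algebraic integer of $K$. For an irreducible character $\alpha$, put
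\[
S(\alpha)=\{2a(\pm\theta_1\pm\theta_2\pm\theta_3)\}\subset\Z/2a .
\]
An element $k\in(\Z/2a)^\times$ determines an embedding $K\to\R$ by $\cos(\pi/a)\mapsto\cos(k\pi/a)$. Write $\alpha^k$ for the corresponding conjugate of $\alpha$. It has angles $k\theta_i$, so $S(\alpha^k)=kS(\alpha)$.

We use the following results of \cite{FS90}; see also \cite{KK}.
\begin{itemize}
\item[(F1)] If $\alpha$ is an irreducible $SU(2)$ character of a Brieskorn sphere $Y$, then $H^1(Y;\ad\alpha)=0$.
\item[(F2)] In this case $\CS(\alpha)=e^2/4a\in\R/\Z$ for any $e\in S(\alpha)$. This fixes our sign convention for $\CS$.
\item[(F3)] On any Seifert sphere with product $a$, the Chern--Simons invariants of flat $SU(2)$ connections are multiples of $1/4a$.
\end{itemize}
Define
\[
G_Y=\{v\in(\Z/2a)^\times\mid v\equiv\pm1 \bmod 2a_i\text{ for each }i\}.
\]
The three signs can be chosen independently, so this group has order $8$.

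\begin{lemma}\label{lem:coset}
The group $G_Y$ determines the set $\{a_1,a_2,a_3\}$. If $\alpha$ is an irreducible $SU(2)$ character with $\CS(\alpha)=1/4a$, then:
\begin{itemize}
\item[(i)] $\alpha^v=\alpha$ for $v\in G_Y$, and $S(\alpha)$ is a coset of $G_Y$ in $(\Z/2a)^\times$;
\item[(ii)] if $a\neq30$, then some $\alpha^k$ is not an $SU(2)$ character.
\end{itemize}
\end{lemma}

\begin{proof}
For $v\in G_Y$, the integer $\gcd(\frac{v+1}2,a)$ is the product of those $a_i$ for which $v\equiv-1\bmod 2a_i$. The $a_i$ are the integers greater than $1$ arising in this way which are minimal for divisibility.

Multiplication by $v\in G_Y$ preserves each $\theta_i$ up to sign and integers. Hence it preserves $\alpha$ and $S(\alpha)$. By (F2), $S(\alpha)$ consists of units, and it has at most $8$ elements. This proves (i).

Suppose that every $\alpha^k$ is an $SU(2)$ character. Then the values of $\alpha$ are integers of $K$ with all conjugates in $[-2,2]$, and there are only finitely many of these. An irreducible matrix group with finitely many traces is finite. The image of $\pi_1(Y)$ in $SO(3)$ is thus finite, perfect and non-trivial, so it is $A_5$. Since $S(\alpha)$ consists of units, $2a_i\theta_i$ is prime to $a_i$, and the image of $x_i$ has order exactly $a_i$. Therefore $\{a_1,a_2,a_3\}=\{2,3,5\}$.
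\end{proof}

An irreducible real-valued character of a finitely generated group comes from a representation in exactly one of $SU(2)$ and $SL_2(\R)$ \cite[Section III.1]{MS}. Representations of the second kind have Euler numbers, as follows.

Let $C_Y$ be the mapping cylinder of the Seifert fibration. It is an orbifold with boundary $Y$ and orbifold fundamental group $\pi_1(Y)/\langle h\rangle$. The base sphere generates $H_2(C_Y;\Q)$ and has square $-1/a$. An irreducible representation $\rho\colon\pi_1(Y)\to SL_2(\R)$ gives a flat orbifold $PSL_2(\R)$-bundle on $C_Y$. Reduce its structure group to $SO(2)$, and let $\eu(\rho)$ be $a$ times its Euler number on the base sphere. The absolute value of $\eu(\rho)$ depends only on the character $\chi$ of $\rho$, and
\begin{equation}\label{eq:euler}
\eu(\rho)\bmod 2a\ \in\ S(\chi).
\end{equation}
Indeed, choose the signs of the $\theta_i$ so that $\rho(x_i)$ is conjugate in $SL_2(\R)$ to the rotation by $2\pi\theta_i$. The real numbers $\theta_i$ determine lifts of the $\rho(x_i)$ to the universal cover of $SL_2(\R)$. Since $x_1x_2x_3=1$, the product of these lifts is an even power $z^{2n}$ of the generator of the center. The Euler number on the base is then $\pm(2\theta_1+2\theta_2+2\theta_3-2n)$; see \cite{JN}.

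The next lemma is a form of the cobordism invariance of the Godbillon--Vey number studied in \cite{BG}.

\begin{lemma}\label{lem:euler}
Let $W$ be as in Proposition~\ref{prop:real}. Suppose that $\rho\colon\pi_1(W)\to SL_2(\R)$ is irreducible on $Y$ and $Y_1$, and trivial on the other boundary components. Then $|\eu(\rho|_Y)|=|\eu(\rho|_{Y_1})|$.
\end{lemma}

\begin{proof}
The flat adjoint bundle extends over the orbifold $C_Y\cup W\cup-C_{Y_1}$, and it is trivial as a flat bundle on the boundary. It splits as the sum of a trivial line bundle and an oriented plane bundle, and we take the splitting to be constant on the boundary. The square of the relative Euler class of the plane bundle is the relative first Pontryagin class. This vanishes rationally, by Chern--Weil theory. The second rational homology has an orthogonal basis consisting of the two base spheres, with squares $-1/a$ and $1/a$. Hence
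\[
-\eu(\rho|_Y)^2/a+\eu(\rho|_{Y_1})^2/a=0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
There is only one Brieskorn sphere with product $30$, so assume $a\neq30$. By Lemma~\ref{lem:coset}, there is a $k$ for which $\alpha^k$ comes from $SL_2(\R)$. Let $e$ be the absolute value of $\eu$ for this character.

Let $v\in G_Y$. The hypothesis gives a real character of $\pi_1(W)$ restricting to $\alpha^{vk}=\alpha^k$ on $Y$ and to $\beta^{vk}$ on $Y_1$. It is irreducible and not unitary, so it comes from a representation $\rho$ in $SL_2(\R)$. For $j\geq2$, the group $\rho(\pi_1(Y_j))$ is unipotent and perfect, hence trivial. By Lemma~\ref{lem:euler} and \eqref{eq:euler},
\[
e\in S(\beta^{vk})=vS(\beta^k).
\]
This also holds for $v=1$, so $vS(\beta^k)$ meets $S(\beta^k)$. The latter set is a coset of $G_{Y_1}$, and so $v\in G_{Y_1}$. Both groups have order $8$. Hence $G_Y=G_{Y_1}$, and Lemma~\ref{lem:coset} finishes the proof.
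\end{proof}

\section{An odd count of flat connections}\label{sec:count}

For the rest of the paper, $Y$ and $W$ are as in Theorem~\ref{thm:odd}. Let $X$ be the orbifold obtained from $C_Y\cup_YW$ by attaching cylindrical ends $[0,\infty)\times Y_j$. It has $b_1=b^+=0$, and its orbifold fundamental group has no subgroup of index two. We write $\Theta$ for the trivial connection. Topological energy is normalized so that the basic instanton on $S^4$ has energy $1$.

\subsection{The Fintushel--Stern moduli space}
The orbifold line bundles on $C_Y$ form an infinite cyclic group. A generator, extended trivially over the rest of $X$, is a line bundle $L$ with $c_1(L)^2=-1/a$. Let $\mathcal M$ be the moduli space of ASD connections on the $SO(3)$-bundle $L\oplus\R$ which have energy $1/4a$ and are asymptotic to $\Theta$ on every end. We recall two facts from \cite{FS85,Fur,FS90}; see also \cite{HK}.
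\begin{itemize}
\item[(M1)] The expected dimension of $\mathcal M$ is $R(Y)=1$. The reducible points correspond to the twists of $L$ by elements of $H^2(W;\Z)$, so their number is odd. All other points have trivial stabilizer.
\item[(M2)] A bubble carries energy at least $1$ at a smooth point, and at least $1/a_i$ at the orbifold point of order $a_i$. Thus there is no bubbling at energies close to $1/4a$ or below.
\end{itemize}

We use the usual small holonomy perturbations \cite{Don87,Don02}, as in \cite[Section 2]{Dae}. If $Y_j$ has product $a$, its flat connections are non-degenerate by (F1). On such an end we choose a perturbation which vanishes near the flat connections, creates no new critical points, and makes the trajectories of energy $1/4a$ regular. The other ends are not perturbed. We then perturb over a compact part of $X$, so that $\mathcal M$ and the finitely many moduli spaces of energy zero introduced next are regular. Now $\mathcal M$ is a one-manifold whose boundary points are the reducibles.

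\subsection{Moduli spaces of energy zero}
Suppose that $Y_1$ has product $a$. Let $\alpha$ and $\beta$ be irreducible $SU(2)$ characters of $Y$ and $Y_1$. Define $Z=Z(\alpha,\beta)$ to be the compact space of $SU(2)$ characters of $\pi_1(W)$ which restrict to $\alpha$ on $Y$, to $\beta$ on $Y_1$, and to $\Theta$ on the remaining boundary components.

A point of $Z$ gives a flat orbifold $SO(3)$ connection on $X$ with trivial stabilizer. The restriction of this connection to $C_Y$ is determined by $\alpha$, and its topological energy is zero. Since $H^1(W;\Z/2)=H^2(W;\Z/2)=0$, all of these connections lie in a single configuration space $\mathcal B$. For the same reason, every flat $SO(3)$ connection on $W$ has a unique lift to $SU(2)$. We form $\mathcal B$ using weighted $L^2_{l,\delta}$ norms, with $l\geq4$ and $\delta>0$ small. Gauge transformations may tend to any element of the stabilizer on each end.

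Near $Z$, the space $\mathcal B$ is a Hilbert manifold, and
\[
s(A)=F_A^+
\]
is a smooth Fredholm section of a Hilbert bundle $\mathcal H$. Its zeros are the flat connections. As $\alpha$ is isolated, $Z$ is open and closed in $s^{-1}(0)$. If $s$ has index zero, let $N(\alpha,\beta)\in\Z/2$ be the number of zeros near $Z$ of a small regular perturbation of $s$. This is independent of the perturbation. We make the same definitions for each end with product $a$.

\begin{prop}\label{prop:count}
After renumbering, parts (i) and (ii) of Theorem~\ref{thm:odd} hold for a pair $\alpha,\beta$ such that $s$ has index zero and $N(\alpha,\beta)=1$.
\end{prop}

\begin{proof}
By (M2), a divergent sequence in $\mathcal M$ has a subsequence converging to a solution on $X$ together with at least one non-constant trajectory on the ends. By (F3), each of these trajectories has topological energy at least $1/4a$. Equality is possible only on an end with product $a$. The possible topological energies form a discrete set. So, for small perturbations, the solution on $X$ has non-negative topological energy.

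It follows that there is exactly one trajectory. It has energy $1/4a$, lies on an end with product $a$, and runs from a flat connection $\beta$ to $\Theta$. Its energy is not an integer, so $\beta$ is non-trivial and hence irreducible. The solution on $X$ has energy zero. By regularity and additivity of the index, it has index $0$ and the trajectory has index $1$. Conversely, the gluing theorem for a non-degenerate irreducible limit \cite[Chapter 4]{Don02} shows that each such pair gives exactly one end of $\mathcal M$.

As the perturbation tends to zero, the solutions of energy zero converge to flat connections with the same limits, because no energy is available for breaking. A flat connection on our bundle has non-trivial isotropy at the orbifold points. Its restriction $\alpha$ to $Y$ is therefore non-trivial, hence irreducible. Thus, for small perturbations, the solutions of energy zero lie near the sets $Z(\alpha,\beta)$.

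The number of ends of $\mathcal M$ is consequently a $\Z/2$-linear combination of the numbers $N(\alpha,\beta)$, with coefficients counting trajectories from $\beta$ to $\Theta$. It is odd by (M1), so some $N(\alpha,\beta)$ equals $1$. Call the corresponding end $Y_1$.

The trajectory shows that $\CS(\beta)=\pm1/4a$. Since $Z(\alpha,\beta)$ is non-empty, $\CS(\alpha)=\CS(\beta)$. Now $-1$ is not a square mod $4$. So (F2), applied to $Y$, shows that the sign is positive. Applied to $Y_1$, it then shows that $Y_1$ has the standard orientation.
\end{proof}

We fix such a pair $\alpha,\beta$ from now on.

\section{The index bundle}\label{sec:index}

The space $Z$ is compact and semialgebraic, so it is a finite complex. The derivative of $s$ along $Z$ has an index bundle $\Ind\in KO(Z)$.

\begin{prop}\label{prop:w}
The total Stiefel--Whitney class of $\Ind$ is $1$.
\end{prop}

\begin{proof}
Fix a representation with character $\beta$. Each point of $Z$ has a unique representative which restricts to this representation on $\pi_1(Y_1)$. These representatives define an $SU(2)$-bundle $\mathbf E$ over $W\times Z$. For $j\geq1$, its restriction to $Y_j\times Z$ is a constant family of flat bundles. Its restriction to $Y\times Z$ is the tensor product of a constant family with a real line bundle on $Z$, because the stabilizer of $\alpha$ is $\pm1$.

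Thus $\ad\mathbf E$ is a constant family on $\partial W\times Z$, and it extends as a constant family over $C_Y$ and the ends. Up to trivial bundles, $\Ind$ is the index of $d^*\oplus d^+$ coupled to this family.

Choose smooth trivializations of the fixed flat $SU(2)$-bundles on the boundary. They give a relative class in complex $K$-theory,
\[
\xi=[\ad\mathbf E\otimes\C]-3\in KU(W\times Z,\partial W\times Z).
\]
Since $W$ has non-empty boundary, it has an almost complex structure. As in \cite{Don87}, this identifies the symbol of $d^*\oplus d^+$ on $W$ with the complex linear symbol of $\bar\partial^*\oplus\bar\partial$. Apply excision and the index theorem for families \cite{AS}. They show that, up to trivial bundles and an overall sign, $\Ind$ is the real class underlying
\[
y=p_!(\xi)\in KU(Z),
\]
where $p\colon W\times Z\to Z$ is the projection. It suffices to prove that $c(y)\equiv1$ mod $2$.

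Let $\widehat W$ be obtained from $W$ by collapsing each boundary component to a separate point. The kernel of
\[
KU(W\times Z,\partial W\times Z)\to KU(\widehat W\times Z)
\]
is generated by products of classes in $KU^1(W,\partial W)$ with classes in $KU^{-1}(Z)$. The map $p_!$ vanishes on these, because a point has no odd $K$-theory. So $y$ depends only on the image of $\xi$ in $KU(\widehat W\times Z)$.

Localize at $2$. A degree one map $\widehat W\to S^4$ is an isomorphism on $\Z_{(2)}$-homology. Therefore
\[
KU(\widehat W\times Z)=KU(Z)\oplus t\cdot KU(Z),
\]
where $t$ is the Bott class of a ball in $W$. It satisfies $t^2=0$ and $\psi^2t=4t$, where $\psi^2$ is the Adams operation, and $p_!(t\eta)=\eta$ for $\eta\in KU(Z)$.

The bundle $\mathbf E$ descends to $\widehat W\times Z$, and it is trivial over the copy of $Z$ coming from $Y_1$. Hence $\mathbf E=2+tV$ for some $V\in KU(Z)$. For any $SU(2)$-bundle we have
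\[
\ad\mathbf E\otimes\C=\mathbf E^2-1=\psi^2\mathbf E+1 .
\]
The first expression gives $y=4V$, and the second gives $y=4\psi^2V$. Thus $y=\psi^2y$ after localizing. Integrally, $ny=n\psi^2y$ for some odd $n$.

By the splitting principle, $c_i(\psi^2y)=2^ic_i(y)$. So $c(y)^n\equiv1$ mod $2$. The group $1+H^{>0}(Z;\Z/2)$ is a $2$-group, and hence $c(y)\equiv1$ mod $2$.
\end{proof}

\section{Points of odd degree on the character variety}\label{sec:odd}

\subsection{A finite-dimensional model}
Choose a presentation $\pi_1(W)=\langle\gamma_1,\dots,\gamma_g\mid w_1,\dots,w_q\rangle$. Represent the generators by embedded loops in the interior of $W$ which meet only at the base point. Regard the character variety of $\pi_1(W)$ as a closed subvariety, over $K$, of the character variety of the free group on the $\gamma_i$.

Let $\mathcal Z$ be the subvariety of characters with boundary values $\alpha,\beta,\Theta,\dots,\Theta$. Each boundary value is defined over $K$. It is also an isolated point of its character variety, as the corresponding $H^1$ vanishes. So $\mathcal Z$ is open and closed in the character variety of $\pi_1(W)$. A real character restricting to $\alpha$ cannot come from $SL_2(\R)$, and therefore
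\[
\mathcal Z(\R)=Z .
\]

Let $U$ be the variety of irreducible characters of the free group, with the characters of $\pi_1(W)$ outside $\mathcal Z$ removed. It is a smooth irreducible $K$-variety of dimension $d=3g-3$. The unitary characters form an open subset of $U(\R)$ containing $Z$. Let $r$ be the tuple of regular functions
\[
\tr(w_k\gamma)-\tr(\gamma),
\]
where $1\leq k\leq q$ and $\gamma$ runs over the words of length at most $3$. In an irreducible representation, these words span the algebra of $2\times2$ matrices. So $\mathcal Z$ is the zero set of $r$ in $U$. Moreover, for $u\in U(\R)$ near $Z$, the norm $|r(u)|$ is comparable to $\max_k|u(w_k)-1|$. Here and below we use the same letter for $u$ and for a representation in $SU(2)$ with character $u$.

Holonomy around the $\gamma_i$ defines a smooth map $\hol$ from a neighborhood of $Z$ in $\mathcal B$ to $U(\R)$, which is the identity on $Z$. It is a submersion, since a connection can be varied independently near one point of each loop. The next lemma compares the two sets of equations for $Z$, in the spirit of \cite{GM}. Norms of self-dual forms are taken in $\mathcal H$.

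\begin{lemma}\label{lem:estimates}
There is a constant $C$ with the following properties.
\begin{itemize}
\item[(i)] For $A\in\mathcal B$ near $Z$, we have $|r(\hol A)|\leq C\|F_A^+\|$.
\item[(ii)] For $u\in U(\R)$ near $Z$, there is $A_u\in\mathcal B$ with $\hol A_u=u$ and $\|F^+_{A_u}\|\leq C|r(u)|$. Moreover, $A_u$ approaches $Z$ as $u$ does.
\end{itemize}
\end{lemma}

\begin{proof}
The topological energy is zero, so $\|F_A^-\|_{L^2}=\|F_A^+\|_{L^2}$. The Bianchi identity reads $d_AF_A^-=-d_AF_A^+$, and $d_A$ has injective symbol on anti-self-dual forms. Interior elliptic estimates and the Sobolev embedding give
\[
\sup_W|F_A|\leq C\|F_A^+\|,
\]
uniformly for $A$ near the compact set $Z$. Each relator bounds a fixed singular disk in $W$. Its holonomy therefore differs from $1$ by at most a constant times $\sup_W|F_A|$. This proves (i).

For (ii) we use the standard construction of almost flat bundles; compare \cite{CGM}. Write $\epsilon=|r(u)|$. Choose a finite good cover $\{O_i\}$ of $W$, and functions $\phi_i$ supported in $O_i$ with $\sum\phi_i^2=1$. Choose words $\gamma_{ij}=\gamma_{ji}^{-1}$, with $\gamma_{ii}=1$, representing transition functions for the universal cover. Regard $g_{ij}=u(\gamma_{ij})$ as a unit quaternion. If $O_i\cap O_j\cap O_k$ is non-empty, then $\gamma_{ij}\gamma_{jk}\gamma_{ki}$ is a fixed product of conjugates of relators and their inverses. So $g_{ij}=g_{ik}g_{kj}+O(\epsilon)$.

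Consider the self-adjoint quaternionic matrix function $P=(\phi_i\phi_jg_{ij})$. On $O_k$, it differs by $O(\epsilon)$, in every $C^n$ norm, from the projection onto the line spanned by the unit vector $v_k=(\phi_ig_{ik})_i$. The connection induced on this line is flat, since $v_k^*dv_k=\sum\phi_i\,d\phi_i=0$. Hence the eigenspaces of $P$ with eigenvalue near $1$ form a quaternionic line bundle whose induced connection has curvature $O(\epsilon)$ in every $C^n$ norm. In a suitable frame, its holonomy around $\gamma_i$ is $u(\gamma_i)+O(\epsilon)$. The construction is continuous in $u$, and it gives the flat connection $u$ when $u\in Z$.

On a collar of each boundary component, this connection is close to $\alpha$, $\beta$ or $\Theta$. Put it in temporal gauge, and in Coulomb gauge on one slice. Since the flat connection has $H^1=0$, the difference between the two connections is then bounded by a constant times the curvature, so it is $O(\epsilon)$. Cut off this difference, and extend by the flat connections over $C_Y$ and the ends. Finally, make the holonomies exactly equal to the $u(\gamma_i)$ by adding one-forms of size $O(\epsilon)$, supported near one point of each loop. The result is $A_u$.
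\end{proof}

Suppose that $\kappa$ is a section of a rank $d$ bundle over a $d$-manifold, with compact zero set. Its \emph{Euler number} is the number, mod $2$, of zeros of a transverse perturbation of $\kappa$ with compact support.

\begin{lemma}\label{lem:model}
Over a neighborhood of $Z$ in $U(\R)$ there are a smooth vector bundle $\Ob$ of rank $d$ and a smooth section $\kappa$ such that
\begin{equation}\label{eq:model}
C^{-1}|r|\leq|\kappa|\leq C|r|,\qquad w(\Ob|_Z)=1,
\end{equation}
for some constant $C$, and the Euler number of $\kappa$ is $N(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Let $A\in Z$. If a one-form $\eta$ represents an element of $\ker Ds$, then $d_A^+\eta=0$, and integration by parts gives $d_A\eta=0$. Suppose that $\eta$ also lies in the kernel of $D\hol$. The $\gamma_i$ generate the orbifold fundamental group of $X$, so $\eta$ is then tangent to the gauge orbit. Thus $Ds$ is injective on $\ker D\hol$. Since $Ds$ has index zero, the image of this subspace is closed and has codimension $d$.

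Choose a smooth rank $d$ subbundle $\Ob\subset\mathcal H$ near $Z$ which is complementary to these images along $Z$. In a local trivialization, the map
\[
A\mapsto(\hol A,\ s(A)\bmod\Ob)
\]
has invertible derivative at each point of $Z$. So $\hol$ maps a neighborhood of $Z$ in the manifold $s^{-1}(\Ob)$ diffeomorphically onto a neighborhood of $Z$ in $U(\R)$. Write $u\mapsto A(u)$ for the inverse, pull back $\Ob$, and put $\kappa(u)=s(A(u))$. This is a finite-dimensional reduction of $s$. Its Euler number is therefore $N(\alpha,\beta)$, and $\Ind=[TU(\R)]-[\Ob]$ on $Z$.

Lemma~\ref{lem:estimates}(i), applied to $A(u)$, gives $|r|\leq C|\kappa|$. The connections $A_u$ and $A(u)$ have the same image under $\hol$. By the inverse function theorem, their distance is at most a constant times $\|s(A_u)\|$. Hence $\|s(A(u))\|\leq C\|s(A_u)\|$, and Lemma~\ref{lem:estimates}(ii) gives the other inequality in \eqref{eq:model}.

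The proof of Proposition~\ref{prop:w} gave a continuous lift of $Z$ to $SU(2)^g$. Along this lift, the tangent bundle of $SU(2)^g$ and the tangent bundle to the conjugation orbits are both trivial. So $TU(\R)$ is stably trivial on $Z$, and Proposition~\ref{prop:w} gives $w(\Ob|_Z)=1$.
\end{proof}

\subsection{Euler numbers and zero-cycles}
Neither $\Ob$ nor $\kappa$ is algebraic. Nevertheless, \eqref{eq:model} allows us to compute the Euler number by blowing up, as one does for localized top Chern classes \cite[Section 14.1]{Ful}.

\begin{lemma}\label{lem:algebraic}
Let $U$ be a smooth irreducible variety of dimension $d\geq1$ over a field $K\subset\R$. Let $\mathcal Z$ be the zero set of a non-zero tuple $r$ of regular functions, and assume that $Z=\mathcal Z(\R)$ is compact. Let $\kappa$ be a smooth section of a rank $d$ bundle $\Ob$, defined near $Z$ and satisfying \eqref{eq:model}. If the Euler number of $\kappa$ is odd, then $\mathcal Z$ has a closed point of odd degree over $K$.
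\end{lemma}

\begin{proof}
By Hironaka's principalization theorem \cite{Hir}, there is a proper morphism $\pi\colon\widetilde U\to U$ over $K$ with the following properties. The variety $\widetilde U$ is smooth, $\pi$ is an isomorphism over $U\setminus\mathcal Z$, and $\pi^*r$ generates the ideal of a divisor $D=\sum m_iD_i$ whose components are smooth and cross normally. Let $\Lambda=\mathcal O(D)$, with canonical section $f$. Then $\pi^*r=f\widetilde r$, where $\widetilde r$ is a tuple of sections generating $\Lambda^{-1}$.

Pass to real points. The map $\pi$ is proper, and it is a diffeomorphism between dense open subsets. So it has degree one mod $2$, and $\pi^*\kappa$ has the same Euler number as $\kappa$. Each $D_i(\R)$ is a compact manifold which maps into $Z$.

In suitable local coordinates, $f$ is a unit times a monomial. A smooth function which is bounded by a constant times the absolute value of a monomial is smoothly divisible by that monomial. So \eqref{eq:model} gives $\pi^*\kappa=\tau(f)$ for a smooth bundle map $\tau\colon\Lambda\to\pi^*\Ob$. The lower bound in \eqref{eq:model} shows that $\tau$ vanishes nowhere. We may thus write
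\[
\pi^*\Ob=\Lambda\oplus Q,\qquad\pi^*\kappa=(f,0).
\]
Over $\pi^{-1}(Z)$ we have $w(Q)=(1+w_1(\Lambda))^{-1}$, so $w_{d-1}(Q)=w_1(\Lambda)^{d-1}$. The mod $2$ Euler class of $\Lambda$, localized by $f$, is dual to $\sum m_i[D_i(\R)]$. By the product formula, the Euler number of $\kappa$ is
\begin{equation}\label{eq:sum}
\sum_im_i\,\big\langle w_1(\Lambda)^{d-1},[D_i(\R)]\big\rangle .
\end{equation}

Choose $d-1$ general $K$-linear combinations of the entries of $\widetilde r$. By Bertini's theorem, they vanish transversely on each $D_i$, along a finite reduced $K$-scheme $T_i$. The pairing in the $i$-th term of \eqref{eq:sum} is the number of real points of $T_i$ mod $2$. The other complex points of $T_i$ come in conjugate pairs, so this number is congruent to the degree of $T_i$ over $K$.

If \eqref{eq:sum} is odd, then some $T_i$ has odd degree, and so it has a closed point of odd degree. The image of this point in $\mathcal Z$ has odd degree as well.
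\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Proposition~\ref{prop:count} gives (i) and (ii), with $N(\alpha,\beta)=1$. Lemma~\ref{lem:model} then gives a section $\kappa$ with odd Euler number satisfying \eqref{eq:model}. The tuple $r$ is non-zero. Otherwise every relator would hold in $SL_2(\C)$ and $\pi_1(W)$ would be free, whereas the perfect group $\pi_1(Y)$ maps to it non-trivially. By Lemma~\ref{lem:algebraic}, $\mathcal Z$ has a closed point of odd degree over $K$. This is the character required in (iii).
\end{proof}

\end{document}
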